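\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\rmd}{\,{\rm d}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Si}{\Sigma}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\newtheorem{Def}[Thm]{Definition}

\title{Harmonic maps and coarse embeddings\\ between symmetric spaces of equal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
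\maketitle

\begin{abstract}
We show that a quasiisometric map, or a coarse embedding, from an irreducible symmetric space of non-compact type to a symmetric space of non-compact type of the same rank lies at bounded distance from a unique harmonic map. Neither the irreducibility nor the equality of the ranks can be dropped. For a reducible source of the same rank as the target, we give a necessary and sufficient condition.
\end{abstract}

\section{Introduction}

\subsection{Main result}

Let us begin with the vocabulary.

All our {\it symmetric spaces} are Riemannian and of non-compact type: they are simply connected, non-positively curved, and have no Euclidean factor. Such a space is a product of irreducible factors, whose metrics we do not normalize. Its {\it rank} is the largest dimension of a flat. The spaces of rank one are the negatively curved ones, and they are irreducible.

A map $f:X\to Y$ between symmetric spaces is {\it quasiisometric} if, for some $c\geq 1$ and all $x,x'$ in $X$,
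$$
c^{-1}d(x,x')-c\;\leq\; d(f(x),f(x'))\;\leq\; c\,d(x,x')+c .
$$
It is a {\it coarse embedding} if this holds with the left-hand side replaced by some function of $d(x,x')$ that tends to infinity. In both cases $f$ is {\it regular}, in the sense of Benjamini, Schramm and Tim\'ar \cite{BST}. This means that $f$ is {\it $c$-regular} for some $c\geq 1$:
\begin{itemize}
\item[$(i)$] one has $d(f(x),f(x'))\leq c\,d(x,x')+c$ for all $x,x'$ in $X$;
\item[$(ii)$] for every $y$ in $Y$, each $1$-separated subset of $\{x\mid d(f(x),y)<1\}$ has at most $c$ points.
\end{itemize}

A $\mathcal C^\infty$ map $h:X\to Y$ is {\it harmonic} if its tension field $\tau(h):={\rm tr}\,D^2h$ vanishes. We write $d(h,f):=\sup_x d(h(x),f(x))$.

Benoist and Hulin proved in \cite{BH1} that a quasiisometric map between rank one symmetric spaces lies at bounded distance from a unique harmonic map. We extend their theorem to every rank.

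\begin{Thm}\label{thmmain}
Let $X$ and $Y$ be symmetric spaces of the same rank. Assume that $X$ is irreducible or, more generally, that $X$ has no more irreducible factors than $Y$. Let $f:X\to Y$ be a regular map, for instance a quasiisometric map or a coarse embedding. Then there is a unique harmonic map $h:X\to Y$ such that $d(h,f)<\infty$.

When $f$ is $c$-regular, $d(h,f)$ is bounded in terms of $X$, $Y$ and $c$ only.
\end{Thm}

It is easy to see that the ranks must be assumed equal. One might expect the assumption on the factors to be superfluous, but it is not.

\begin{Prop}\label{procounter}
There exist quasiisometric maps
$$
a)\;\; \HH^2\to\HH^2\times\HH^2
\qquad\mbox{and}\qquad
b)\;\; \HH^2\times\HH^3\to {\rm SL}_3(\C)/{\rm SU}(3)
$$
that are at infinite distance from every harmonic map. Here $\HH^p$ is the real hyperbolic space of curvature $-1$.
\end{Prop}

For an arbitrary pair of spaces of the same rank, we can say exactly which maps admit a harmonic representative. Let $\si_{x,R}$ be the harmonic measure of the ball $B(x,R)$ of $X$, seen from its center. For a continuous map $f:X\to Y$, set
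$$
m_f(R):=\inf_{x,\,b}\Big(\int b\circ f\rmd\si_{x,R}\;-\;b(f(x))\Big),
$$
where $x$ runs over $X$ and $b$ over the Busemann functions of $Y$. We say that $f$ is {\it stable} if $m_f(R)$ tends to $+\infty$ with $R$. This is a variant of a notion due to Riestenberg and Smillie \cite{RS}. It is unchanged by bounded perturbations of $f$, and every regular map is a bounded perturbation of a continuous one.

\begin{Thm}\label{thmiff}
Let $f:X\to Y$ be a continuous regular map between symmetric spaces of the same rank. There is at most one harmonic map $h$ with $d(h,f)<\infty$. Such a map exists if and only if $f$ is stable.
\end{Thm}

\subsection{Previous results}

In rank one, the problem goes back to conjectures of Schoen and of Li and Wang. Uniqueness was proved by Li and Wang \cite{LW}. Existence was obtained by Markovic \cite{Ma1,Ma2} and Lemm and Markovic \cite{LM} for $X=Y=\HH^p$, and then by Benoist and Hulin \cite{BH1} in general. It was later extended to coarse embeddings between pinched Hadamard manifolds \cite{BH2}, to proper Gromov hyperbolic CAT(0) targets by Sidler and Wenger \cite{SW}, and to non-collapsing maps by To\v si\'c \cite{To}. In all these results both spaces are Gromov hyperbolic.

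The closest work to ours is that of Riestenberg and Smillie \cite{RS}. They prove that a coarse Lipschitz map that is stable in their sense, from a complete manifold with Ricci curvature bounded below to a proper CAT(0) space, lies at bounded distance from a harmonic map. They also prove uniqueness for stable maps between symmetric spaces. Thus the ``if'' part of Theorem \ref{thmiff} is essentially theirs.

They establish stability for two families of maps. The first consists of maps that are equivariant under a Zariski dense representation of a cocompact group. The second consists of certain Anosov-like embeddings, such as the positive ones from $\HH^2$ to the symmetric space of ${\rm PGL}_d(\R)$; there the source is necessarily Gromov hyperbolic.

The new points here are the stability of all the maps in Theorem \ref{thmmain}, without equivariance or transversality assumptions, the necessity of stability in equal rank, and its failure in Proposition \ref{procounter}.$b$.

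\subsection{Motivation}

Coarsely surjective quasiisometric maps between irreducible spaces of higher rank are close to homotheties, by Kleiner and Leeb \cite{KL} and Eskin and Farb \cite{EF}. Fisher and Whyte \cite{FW} showed that quasiisometric embeddings in equal rank are often close to totally geodesic maps; see also Nguyen \cite{Ng}. For such maps the existence of $h$ is clear.

However, Fisher and Whyte also found quasiisometric embeddings between spaces of the same rank for which no totally geodesic embedding exists. The following case contains their main examples.

\begin{Cor}
For $r\geq 2$, every coarse embedding of ${\rm SL}_{r+1}(\R)/{\rm SO}(r+1)$ into ${\rm Sp}_{2r}(\R)/{\rm U}(r)$ lies at bounded distance from a unique harmonic map.
\end{Cor}

Moreover these rigidity theorems do not apply to coarse embeddings, which need not send flats to quasiflats a priori. Theorem \ref{thmmain} provides a canonical representative in all these cases.

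The first step of our proof has the following consequence.

\begin{Cor}\label{corrank}
If there is a regular map $X\to Y$ between two symmetric spaces, then ${\rm rank}\,X\leq{\rm rank}\,Y$.
\end{Cor}

For coarse embeddings this is due to Bensaid \cite{Be}. The case of regular maps is mentioned as open by Hume, Mackay and Tessera \cite{HMT}.

\subsection{Strategy}

Chapter \ref{secsym} collects facts on symmetric spaces. In Chapter \ref{secharm} we recall why a stable map is close to a harmonic map. The real task is to prove stability, and this takes three steps.

The first step (Chapter \ref{sechull}) turns stability into an inequality between vectors. We identify $X$ and $Y$ with solvable groups $S=NA$ and $S'=N'A'$. The group $S$ acts on the compact space $\Om$ of the limits of $f$ under changes of base points, and this action carries a cocycle with values in $S'$. Averaging the cocycle against an ergodic $S$-invariant probability measure yields a linear map $T:\fa\to\fa'$ between the Lie algebras of $A$ and $A'$. The map $f$ is stable as soon as, for each such measure,
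\begin{equation}\label{eqnpos}
\langle\xi,TH\rangle>0\quad\mbox{for all non-zero $\xi$ in the closed Weyl chamber $\fa'^+$}.
\end{equation}
Here $H\in\fa$ is dual to the sum of the positive roots of $X$.

The second step (Chapter \ref{seclyap}) describes $T$. The exponential growth of $X$ forces $T$ to be injective. In equal rank $T$ is therefore onto, and this allows us to conjugate the cocycle so that it sends root groups to root groups. Hence $T$ sends walls to walls. The commutation relations between root groups then constrain the angles between these walls.

The third step (Chapter \ref{secroot}) deduces \eqref{eqnpos} from these constraints, by an elementary argument on root systems. This is the only place where the assumption on the factors is used. We conclude in Chapter \ref{secend}.

Several of these ideas have a history. Shalom \cite{Sh}, following Gromov, studied coarse embeddings of amenable groups through cocycles over invariant measures. The reduction of our cocycle is a triangular case of Oseledets' theorem. Comparing Lyapunov exponents with roots is a standard device in higher rank dynamics \cite{Zi,BRW}. Linear maps sending walls to walls appear in \cite{FW,Ng} as derivatives of maps between asymptotic cones. We use neither asymptotic cones nor quasiflats.

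\section{Symmetric spaces}\label{secsym}

This chapter fixes the notation and gathers a few preliminary lemmas. We refer to \cite{Eb} for symmetric spaces and to \cite{Bo} for root systems.

\subsection{Horospherical coordinates}

\begin{quotation}
We express the Laplacian of $X$ and the Busemann functions of $Y$ in terms of solvable groups.
\end{quotation}

Let $G$ be the identity component of the isometry group of $X$, let $K$ be the stabilizer of a point $o$, and let $G=NAK$ be an Iwasawa decomposition. We write $e^a$ for the exponential of $a\in\fa$. Let $\Si\subset\fa^*$ be the set of restricted roots and $\Si^+$ the set of positive roots, so that $\fn=\bigoplus_{\al\in\Si^+}\fg_\al$. Let $\fa^+$ be the closed Weyl chamber. For $\al\in\Si$ we set $U_\al:=\exp(\bigoplus_{t>0}\fg_{t\al})$.

The solvable group $S:=NA$ acts simply transitively on $X$, and so inherits a left-invariant metric. Define $H\in\fa$ by
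$$
\langle H,a\rangle=\sum_{\al\in\Si^+}(\dim\fg_\al)\,\al(a)\qquad\mbox{for all $a\in\fa$}.
$$
This vector lies in the interior of $\fa^+$. Let $(E_i)$ be an orthonormal basis of the Lie algebra $\fs$ of $S$, seen as left-invariant vector fields. Since ${\rm div}\,E_i=-{\rm tr}\,{\rm ad}\,E_i=-\langle H,E_i\rangle$, the Laplacian of $X$ is
\begin{equation}\label{eqnlap}
\Delta=\sum_iE_i^2-H .
\end{equation}

Let $d_x$ be the distance to a point $x$. For a unit vector $a\in\fa^+$ and $t>0$, the Hessian of $d_o$ at $e^{ta}o$ is non-negative, and is at least $\al(a)$ on the subspace attached to each positive root $\al$. Hence, as distributions,
\begin{equation}\label{eqnlapdist}
\Delta d_x\;\geq\;\delta_X:=\min\{\langle H,a\rangle\mid a\in\fa^+,\ \|a\|=1\}>0 .
\end{equation}
On the other hand the curvature is bounded below, so that $\Delta(1+d_x^2)^{1/2}$ is bounded above by a constant $C_X>0$.

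\begin{Lem}\label{lemmean}
Let $u$ be a continuous function and $\widetilde u$ a $\mathcal C^2$ function on $X$, with $|u-\widetilde u|\leq C_0$ and $\Delta\widetilde u\geq\eps>0$. Then, for all $x\in X$ and $R>0$,
$$
\int u\rmd\si_{x,R}-u(x)\;\geq\;\eps\,C_X^{-1}(R-1)-2C_0 .
$$
\end{Lem}

\begin{proof}
The function $\widetilde u-\eps\,C_X^{-1}(1+d_x^2)^{1/2}$ is subharmonic.
\end{proof}

The objects attached to $Y$ are denoted by the same letters with a prime. Define $\pi:Y\to\fa'$ by $\pi(n\,e^a o')=a$ for $n\in N'$ and $a\in\fa'$. For a unit vector $\xi\in\fa'^+$, the Busemann function of the ray $t\mapsto e^{t\xi}o'$ is
$$
b_\xi:=-\langle\xi,\pi\rangle .
$$
For every Busemann function $b$ and every $y\in Y$, there are $g'\in G'$ and such a vector $\xi$ with $g'y=o'$ and $b=b_\xi\circ g'+b(y)$.

Let $\fn'_\xi$ be the sum of the spaces $\fg'_\be$ with $\be\in\Si'^+$ and $\be(\xi)=0$, and let $S'_\xi:=\exp(\fn'_\xi)A'$. The orbit $Y_\xi:=S'_\xi o'$ is the {\it parallel set} of the geodesic $t\mapsto e^{t\xi}o'$, that is, the union of the geodesics parallel to it. The Hessian of $b_\xi$ is left-invariant on $S'$, with eigenvalue $0$ on $\fa'$ and $\be(\xi)$ on $\fg'_\be$. Its kernel is thus the tangent distribution of the foliation by the cosets $sS'_\xi$.

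\subsection{Commutators}

\begin{quotation}
We explain how the commutator of two unipotent elements detects the angle between two roots.
\end{quotation}

\begin{Lem}\label{lemcomm}
Let $\be_1,\be_2\in\Si'$ be non-proportional roots. Let $z_i\in U'_{\be_i}\smallsetminus\{1\}$ and $z:=z_1^{-1}z_2^{-1}z_1z_2$.\\
$a)$ If $z=1$, then $\langle\be_1,\be_2\rangle\geq0$.\\
$b)$ If $z\in U'_\be$ for a root $\be$ in the open cone spanned by $\be_1$ and $\be_2$, then the angle between $\be_1$ and $\be_2$ is not $3\pi/4$.
\end{Lem}

\begin{proof}
We may assume that all these roots are indivisible.

$a)$ The logarithms of $z_1$ and $z_2$ commute. Hence so do their lowest non-zero components $Z_i\in\fg'_{t_i\be_i}$, where $t_i\in\{1,2\}$. The vector $Z_1$ belongs to an $\mathfrak{sl}_2$-triple whose semisimple element is the coroot of $t_1\be_1$. For this triple $Z_2$ is a highest weight vector. Its weight, which is a positive multiple of $\langle\be_1,\be_2\rangle$, is therefore non-negative.

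$b)$ Assume that the angle is $3\pi/4$. The roots in the plane of $\be_1$ and $\be_2$ form a system of type $B_2$ or $BC_2$ with basis $(-\be_1,-\be_2)$. Extend this basis to a basis of $\Si'$. Let $P$ be the corresponding minimal parabolic subgroup, and $s_i$ the reflection attached to $\be_i$.

We use the Bruhat decomposition of $G'$ relative to $P$ (see \cite{BT}). One has $z_i^{\pm1}\in Ps_iP$. Since $s_1s_2$ has order $4$, the word $s_1s_2s_1s_2$ is reduced, and $z$ lies in the cell $Ps_1s_2s_1s_2P$, of length $4$. But $\be$ is either $s_1(\be_2)$ or $s_2(\be_1)$, say the first. Then $U'_\be$ is contained in $Ps_1P\,(P\cup Ps_2P)\,Ps_1P$, which is a union of cells of length at most $3$. This is a contradiction.
\end{proof}

\subsection{Regular maps}

\begin{quotation}
We check that regular maps can be perturbed and smoothed.
\end{quotation}

\begin{Lem}\label{lemreg}
Let $f:X\to Y$ be $c$-regular. There is $C=C(Y,c)$ such that, for all $y\in Y$ and $t\geq0$, each $1$-separated subset of $f^{-1}(B(y,t))$ has at most $Ce^{Ct}$ points. In particular this preimage is covered by at most $Ce^{Ct}$ balls of radius $1$.
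\end{Lem}

\begin{proof}
The number of open unit balls needed to cover $B(y,t)$ grows at most exponentially with $t$.
\end{proof}

It follows that a map at bounded distance from a regular map is regular. It is also clear that a pointwise limit of $c$-regular maps is $c$-regular.

We call a map {\it tame} if it is regular, $\mathcal C^\infty$, and its covariant derivatives of each order $p\geq1$ are bounded.

\begin{Fact}\label{factsmooth}
Every $c$-regular map $f:X\to Y$ lies at bounded distance from a tame map $\widetilde f$. The distance $d(f,\widetilde f)$, the regularity constant of $\widetilde f$ and the bounds on its derivatives depend only on $X$, $Y$ and $c$.
\end{Fact}

This is \cite[Proposition 3.4]{BH1}. It is stated there for quasiisometric maps, but its proof uses only Condition $(i)$. After making $f$ Borel, one defines $\widetilde f(x)$ as the center of mass of the image under $f$ of a smooth radial probability measure on $B(x,1)$.

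\section{Harmonic maps}\label{secharm}

In this chapter we prove that stable maps are close to harmonic maps.

\begin{Prop}\label{proexist}
Let $f:X\to Y$ be a $\mathcal C^\infty$ map with $\|Df\|\leq L$ and $\|\tau(f)\|\leq L$. Assume that $m_f(\ell)\geq1$ for some $\ell>0$. Then there is a harmonic map $h:X\to Y$ such that $d(h,f)$ is bounded in terms of $X$, $L$ and $\ell$.
\end{Prop}

This is a version of the main theorem of \cite{RS}. Since our definition of stability is slightly different, we include a proof. It follows the scheme of \cite{BH1}, and the use of the Ptolemy inequality is taken from \cite{RS}.

\subsection{The Dirichlet problem}\label{secdirichlet}

\begin{quotation}
We recall some classical facts, and reduce Proposition \ref{proexist} to a uniform estimate on balls.
\end{quotation}

For a map $f:X\to Y$ and a function $F$ on $Y$, both smooth, one has
\begin{equation}\label{eqncomp}
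\Delta(F\circ f)={\rm tr}\,D^2F(Df,Df)+DF(\tau(f)).
\end{equation}
Hence a harmonic map pulls back convex functions to subharmonic functions.

Cheng's estimate \cite{Ch} says that if $h:B(x,1)\to Y$ is harmonic with values in a ball of radius $R_0$, then $\|Dh(x)\|\leq CR_0$, where $C$ depends only on $X$. Together with the Schauder estimates it has two consequences. A harmonic map at bounded distance from a regular map is tame. A locally uniformly bounded sequence of harmonic maps subconverges to a harmonic map.

For $R>0$, let $h_R:B(o,R)\to Y$ be the harmonic map equal to $f$ on the boundary sphere \cite{Ha}. It is enough to bound
$$
\rho:=\max_{B(o,R)}d(h_R,f)
$$
in terms of $X$, $L$ and $\ell$. Indeed, a limit of the maps $h_R$ as $R\to\infty$ then satisfies the conclusion of Proposition \ref{proexist}.

\subsection{Boundary and interior estimates}

\begin{quotation}
We bound $\rho$ by studying $h_R$ near a point where the maximum is reached.
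\end{quotation}

\begin{proof}[Proof of Proposition \ref{proexist}]
We write $h=h_R$, and we denote by $C$ various constants depending only on $X$, $L$ and $\ell$. Let $x$ be a point where $d(h(x),f(x))=\rho$.

{\it First step: the point $x$ is far from the boundary.} The distance is a convex function on $Y\times Y$, so \eqref{eqncomp} gives $\Delta\,d(h,f)\geq-L$ as distributions. By \eqref{eqnlapdist}, the function $d(h,f)-L\delta_X^{-1}(R-d_o)$ is subharmonic. It vanishes on the boundary, hence $\rho\leq L\delta_X^{-1}(R-d(o,x))$. We may therefore assume that $\rho\geq1$ and that $B(x,\ell+2)$ lies in the interior of $B(o,R)$.

{\it Second step: one has $\|Dh\|\leq C\sqrt\rho$ on $B(x,\ell)$.} The function $w:=d_{f(x)}^2\circ h$ satisfies $\Delta w\geq2\|Dh\|^2$, for the Hilbert--Schmidt norm. Moreover $w(x)=\rho^2$, and $w\leq(\rho+L(\ell+2))^2$ on $B(x,\ell+2)$. The Green function of this ball with pole $x$ is at least $C^{-1}$ on $B(x,\ell+1)$. Green's formula thus gives
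$$
\int_{B(x,\ell+1)}\|Dh\|^2\;\leq\; C\Big(\int w\rmd\si_{x,\ell+2}-w(x)\Big)\;\leq\; C\rho .
$$
The Bochner formula gives $\Delta\|Dh\|^2\geq-C\|Dh\|^2$. Our claim follows from the mean value inequality for subsolutions \cite[Theorem 9.20]{GT}.

{\it Third step: conclusion.} For $z$ in $B(x,\ell)$, set
$$
p(z):=d(h(x),f(z))-\rho\quad\mbox{and}\quad q(z):=d(f(x),h(z))-\rho .
$$
One has $|p|\leq L\ell$ and, by the second step, $|q|\leq C\sqrt\rho$. The Ptolemy inequality, which holds in every CAT(0) space \cite{FLS}, gives
$$
(\rho+p(z))(\rho+q(z))\;\leq\;\rho\,d(h(z),f(z))+d(h(x),h(z))\,d(f(x),f(z))\;\leq\;\rho^2+C\sqrt\rho .
$$
Hence $p+q\leq C/\sqrt\rho$. The function $q$ is subharmonic and vanishes at $x$, so that $\int p\rmd\si_{x,\ell}\leq C/\sqrt\rho$.

Let $b$ be the Busemann function of the ray from $f(x)$ through $h(x)$, normalized by $b(f(x))=0$. The triangle inequality gives $b\circ f\leq p$. Therefore $1\leq m_f(\ell)\leq C/\sqrt\rho$, and $\rho$ is bounded.
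\end{proof}

\section{Invariant measures}\label{sechull}

In this chapter we reduce stability to Inequality \eqref{eqnpos}. The ranks of $X$ and $Y$ are arbitrary.

\subsection{Hulls and their cocycles}

\begin{quotation}
We attach to a tame map a compact $S$-space, and to each invariant measure on this space a linear map.
\end{quotation}

A {\it recentering} of a map $f:X\to Y$ is a map $\ph=g'\circ f\circ g$, with $g\in G$ and $g'\in G'$, such that $\ph(o)=o'$.

\begin{Def}
A {\rm hull} is a non-empty set $\Om$ of $\mathcal C^\infty$ maps $\ph:X\to Y$ with $\ph(o)=o'$ that is compact for the $\mathcal C^\infty$ topology, is invariant under recentering, and whose elements are $c$-regular for one and the same $c$.
\end{Def}

The elements of a hull are tame, with uniform bounds. Conversely, by Ascoli's theorem, the closure of the set of recenterings of a tame map $f$ is a hull $\Om_f$. The same holds for a family of tame maps with uniform bounds.

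Let $\Om$ be a hull. For $\ph\in\Om$ and $s\in S$, define $\chi(\ph,s)\in S'$, $\ph s\in\Om$ and $v(\ph,s)\in\fa'$ by
$$
\chi(\ph,s)\,o'=\ph(so),\qquad \ph s:=\chi(\ph,s)^{-1}\circ\ph\circ s,\qquad v(\ph,s):=\pi(\ph(so)).
$$
This defines a continuous right action of $S$ on $\Om$, and two continuous cocycles:
$$
\chi(\ph,st)=\chi(\ph,s)\,\chi(\ph s,t),\qquad v(\ph,st)=v(\ph,s)+v(\ph s,t).
$$

Since $S$ is solvable, every non-empty compact $S$-invariant subset of $\Om$ carries an ergodic $S$-invariant probability measure. For an $S$-invariant probability measure $\la$, the map $s\mapsto\int v(\ph,s)\rmd\la(\ph)$ is a continuous homomorphism. Hence the formula
$$
T_\la a:=\int_\Om v(\ph,e^a)\rmd\la(\ph)
$$
defines a linear map $T_\la:\fa\to\fa'$. We call it the {\it Lyapunov map} of $\la$.

Define a continuous map $\Psi:\Om\to\fa'$ by $\Psi(\ph):=-\Delta(\pi\circ\ph)(o)$. By the cocycle relation, for $s\in S$ and a unit vector $\xi\in\fa'^+$,
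\begin{equation}\label{eqnpsi}
\Delta(b_\xi\circ\ph)(so)=\langle\xi,\Psi(\ph s)\rangle .
\end{equation}

\begin{Lem}\label{lemdrift}
For every $S$-invariant probability measure $\la$ on $\Om$, one has $\int\Psi\rmd\la=T_\la H$.
\end{Lem}

\begin{proof}
For $E\in\fs$, let $F_E(\ph)$ be the derivative at $t=0$ of $v(\ph,e^{tE})$. The derivative at time $t$ is then $F_E(\ph e^{tE})$. By \eqref{eqnlap},
$$
\Psi(\ph)=F_H(\ph)-\sum_i\frac{\rm d}{{\rm d}t}\Big|_{t=0}F_{E_i}(\ph e^{tE_i}).
$$
The first term has integral $T_\la H$. The others have integral zero because $\la$ is invariant.
\end{proof}

\subsection{A criterion for stability}

\begin{quotation}
We use the amenability of $S$ to pass from invariant measures to a uniform estimate.
\end{quotation}

\begin{Prop}\label{procrit}
Let $\Om$ be a hull. Assume that $T=T_\la$ satisfies \eqref{eqnpos} for every ergodic $S$-invariant probability measure $\la$ on $\Om$. Then there are $\eps_0,C_0>0$ such that every map $f$ whose recenterings belong to $\Om$ satisfies $m_f(R)\geq\eps_0R-C_0$ for all $R>0$.
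\end{Prop}

\begin{proof}
We claim that there are $\eps>0$ and a compactly supported probability measure $\mu$ on $S$ such that
\begin{equation}\label{eqnfolner}
\int_S\langle\xi,\Psi(\ph s)\rangle\rmd\mu(s)\geq\eps\quad\mbox{for all $\ph\in\Om$ and all unit $\xi\in\fa'^+$}.
\end{equation}
Indeed, choose compactly supported probability measures $\mu_j$ on $S$ that are asymptotically invariant under right translations. If the claim fails, there are $\ph_j$ and $\xi_j$ for which the integral against $\mu_j$ is less than $1/j$. After extraction, $\xi_j$ converges to a unit vector $\xi$, and the images of $\mu_j$ under $s\mapsto\ph_js$ converge to an invariant probability measure $\la$. One has $\langle\xi,\int\Psi\rmd\la\rangle\leq0$, and the same inequality holds for some ergodic component of $\la$. By Lemma \ref{lemdrift}, this contradicts \eqref{eqnpos}.

Now let $b$ be a Busemann function and $u:=b\circ f$. Define a function on $X$ by
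$$
\widetilde u(go):=\int_K\int_Su(gks\,o)\rmd\mu(s)\rmd k\qquad(g\in G).
$$
The difference $|\widetilde u-u|$ is bounded in terms of $\Om$ and $\mu$. When functions on $X$ are lifted to $G$, the Laplacian acts as a Casimir operator, which commutes with right translations. Hence
$$
\Delta\widetilde u(go)=\int_K\int_S(\Delta u)(gks\,o)\rmd\mu(s)\rmd k .
$$
For each $g$ and $k$, the function $u\circ gk$ is, up to an additive constant, of the form $b_\xi\circ\ph$ with $\ph\in\Om$. So \eqref{eqnpsi} and \eqref{eqnfolner} give $\Delta\widetilde u\geq\eps$. We conclude with Lemma \ref{lemmean}.
\end{proof}

\section{The Lyapunov map}\label{seclyap}

This chapter is the heart of the proof. We fix a hull $\Om$ and an ergodic $S$-invariant probability measure $\la$ on $\Om$, and we write $T=T_\la$.

When $T$ is bijective, we endow $\fa^*$ with the scalar product $(\cdot,\cdot)_T$ defined by $(\be_1\circ T,\be_2\circ T)_T=\langle\be_1,\be_2\rangle$ for $\be_1,\be_2\in\fa'^*$.

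\begin{Prop}\label{prolyap}
$a)$ The map $T$ is injective.\\
Assume now that $X$ and $Y$ have the same rank, so that $T$ is bijective.\\
$b)$ For every $\al\in\Si^+$ there is $\be\in\Si'^+$ such that $\be\circ T$ is a positive multiple of $\al$.\\
$c)$ Let $\al_1,\al_2$ be distinct simple roots of $\Si$. If $\al_1+\al_2$ is not a root, then $(\al_1,\al_2)_T\geq0$. If the roots in their span form a system of type $A_2$, then their angle for $(\cdot,\cdot)_T$ is not $3\pi/4$.\\
$d)$ There is no unit vector $\xi\in\fa'^+$ such that $\ph(X)\subset Y_\xi$ for almost every $\ph$.
\end{Prop}

\subsection{Two estimates}

\begin{quotation}
We first show that $v$ is asymptotically linear along $A$. We then show that a regular map cannot concentrate an expanding orbit of a root group.
\end{quotation}

\begin{Lem}\label{lembirkhoff}
For every $a\in\fa$ and almost every $\ph$, the sequence $\frac1kv(\ph,e^{ka})$ converges to $Ta$ as $k\to\pm\infty$.
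\end{Lem}

\begin{proof}
The group $A$ acts ergodically, by Mautner's argument. Indeed, let $F\in L^2(\la)$ be $A$-invariant and let $n\in N$. Then $\|nF-F\|$ is unchanged when $n$ is replaced by one of its $A$-conjugates, and these accumulate at $1$. So $F$ is $S$-invariant, hence constant.

By Birkhoff's theorem the limit as $k\to+\infty$ exists almost everywhere and has integral $Ta$. It is $A$-invariant because, for $t\in A$, the difference
$$
v(\ph t,e^{ka})-v(\ph,e^{ka})=v(\ph e^{ka},t)-v(\ph,t)
$$
is bounded. Hence it equals $Ta$. For $k\to-\infty$, replace $a$ by $-a$.
\end{proof}

For $\al\in\Si^+$, let $\nu_\al$ be the normalized restriction of the Haar measure of $U_\al$ to a compact neighborhood of $1$.

\begin{Lem}\label{lemcount}
Let $\al\in\Si^+$ and $a\in\fa$ with $\al(a)<0$. There is $\eps>0$ such that, uniformly for $\ph\in\Om$ and $y\in Y$,
$$
\lim_{k\to+\infty}\nu_\al\big(\{u\mid d(\ph(ue^{ka}o),y)\leq\eps k\}\big)=0 .
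$$
\end{Lem}

\begin{proof}
Let $Q$ be the compact set of $u\in U_\al$ with $d(o,uo)\leq2$. If $ue^{ka}o$ and $u_0e^{ka}o$ lie in the same ball of radius $1$, then $u\in u_0\,e^{ka}Qe^{-ka}$. Since $\al(a)<0$, the measure of this set is at most $C'e^{-\delta k}$, for some $C',\delta>0$. By Lemma \ref{lemreg}, the set $\ph^{-1}(B(y,\eps k))$ is covered by $Ce^{C\eps k}$ balls of radius $1$. It suffices to take $\eps<\delta/C$.
\end{proof}

\subsection{Injectivity}

\begin{quotation}
We show that a vector in the kernel of $T$ would contradict Lemma \ref{lemcount}.
\end{quotation}

\begin{proof}[Proof of Proposition \ref{prolyap}.$a$]
Assume that $Ta=0$ with $a\neq0$. We claim that, for almost every $\ph$,
\begin{equation}\label{eqnsublin}
d(o',\ph(e^{ka}o))=o(k)\quad\mbox{as $k\to+\infty$}.
\end{equation}
Set $v_j:=v(\ph,e^{ja})$. By Lemma \ref{lembirkhoff}, one has $M_k:=\max_{0\leq j\leq k}\|v_j\|=o(k)$. The cocycle relation gives
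$$
\chi(\ph,e^{ka})=(e^{v_0}n_0e^{-v_0})\cdots(e^{v_{k-1}}n_{k-1}e^{-v_{k-1}})\,e^{v_k},
$$
where the $n_j$ lie in a fixed compact subset of $N'$.

In a suitable basis of $\fg'$, the adjoint action of each of the first $k$ factors is the identity plus a strictly upper triangular matrix of norm at most $Ce^{CM_k}$. A product of $\dim\fg'$ strictly upper triangular matrices vanishes. Expanding the product, we get
$$
\log\|{\rm Ad}\,\chi(\ph,e^{ka})\|=O(M_k+\log k)=o(k).
$$
The Cartan decomposition gives $d(o',so')\leq C(1+\log\|{\rm Ad}\,s\|)$ for $s\in G'$. This proves \eqref{eqnsublin}.

Replacing $a$ by $-a$ if necessary, we find $\al\in\Si^+$ with $\al(a)<0$. One has
$$
d(o',\ph(ue^{ka}o))\;\leq\; d(o',\ph(uo))+d(o',(\ph u)(e^{ka}o)).
$$
When $(\ph,u)$ has law $\la\otimes\nu_\al$, the point $\ph u$ has law $\la$. By \eqref{eqnsublin}, the left-hand side divided by $k$ tends to $0$ in probability. This contradicts Lemma \ref{lemcount}.
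\end{proof}

\begin{proof}[Proof of Corollary \ref{corrank}]
By Fact \ref{factsmooth} there is a hull. It carries an ergodic invariant probability measure, whose Lyapunov map is injective.
\end{proof}

\subsection{Reduction of the cocycle}

\begin{quotation}
From now on $X$ and $Y$ have the same rank. We conjugate $\chi$ so that it sends $A$ into $A'$.
\end{quotation}

Since $T$ is onto, we can fix $a_0\in\fa$ such that $\be(Ta_0)\neq0$ for all $\be\in\Si'$.

\begin{Lem}\label{lemreduc}
There is a Borel map $n:\Om\to N'$ such that, for almost every $\ph$,
$$
n(\ph)^{-1}\chi(\ph,e^{a_0})\,n(\ph e^{a_0})\in A'.
$$
If $\ph(X)\subset Y_\xi$ for almost every $\ph$, one can choose $n$ with values in $\exp(\fn'_\xi)$.
\end{Lem}

\begin{proof}
Write $\theta\ph:=\ph e^{a_0}$ and $v_k(\ph):=v(\ph,e^{ka_0})$. Call a Borel map $w:\Om\to\fn'$ {\it tempered} if $\log^+\|w(\theta^k\ph)\|=o(|k|)$ almost everywhere as $k\to\pm\infty$. Polynomial expressions in tempered maps are tempered. We denote by $w_\be$ the component of $w$ in $\fg'_\be$.

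Let $\fn'_j$ be the sum of the root spaces of height at least $j$. We construct by induction Borel maps $n_j:\Om\to N'$ such that, almost everywhere,
$$
n_j(\ph)^{-1}\chi(\ph,e^{a_0})\,n_j(\theta\ph)=e^{w(\ph)}e^{v_1(\ph)},
$$
with $w$ tempered and with values in $\fn'_j$. We start with $n_1=1$.

Assume that $n_j$ is constructed. For each root $\be$ of height $j$, set
\begin{align*}
q_\be(\ph)&:=\sum_{k\geq0}e^{\be(v_k(\ph))}\,w_\be(\theta^k\ph)&&\mbox{if $\be(Ta_0)<0$},\\
q_\be(\ph)&:=-\sum_{k\leq-1}e^{\be(v_k(\ph))}\,w_\be(\theta^k\ph)&&\mbox{if $\be(Ta_0)>0$}.
\end{align*}
By Lemma \ref{lembirkhoff}, for almost every $\ph$ and every $\eta>0$ there is $C$ such that, for all integers $k$,
$$
|\be(v_k(\ph))-k\be(Ta_0)|+\log^+\|w(\theta^k\ph)\|\leq\eta|k|+C .
$$
Moreover $v_k(\theta^p\ph)=v_{p+k}(\ph)-v_p(\ph)$. Taking $\eta<|\be(Ta_0)|$, we see that the series converges and that $\|q_\be(\theta^p\ph)\|=O(e^{2\eta|p|})$. Thus $q_\be$ is tempered. By construction,
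\begin{equation}\label{eqncohom}
q_\be(\ph)=w_\be(\ph)+e^{\be(v_1(\ph))}q_\be(\theta\ph).
\end{equation}

Let $q$ be the sum of these maps $q_\be$, and $n_{j+1}:=n_je^q$. The map $w$ is then replaced by
$$
\ph\mapsto\log\big(e^{-q(\ph)}\,e^{w(\ph)}\,\exp({\rm Ad}(e^{v_1(\ph)})\,q(\theta\ph))\big).
$$
This map is tempered, by the Campbell--Hausdorff formula. It takes values in $\fn'_{j+1}$, by \eqref{eqncohom} and the inclusion $[\fn',\fn'_j]\subset\fn'_{j+1}$. Since $\fn'_j=0$ for large $j$, this proves the first assertion.

If $\ph(X)\subset Y_\xi$ almost everywhere, then $\chi$ takes values in $S'_\xi$. As $\fn'_\xi$ is a subalgebra and a sum of root spaces, all the maps $w$ and $q$ above take values in $\fn'_\xi$.
\end{proof}

We now define $z(\ph,s)\in N'$, for all $\ph\in\Om$ and $s\in S$, by
\begin{equation}\label{eqndefz}
n(\ph)^{-1}\chi(\ph,s)\,n(\ph s)=z(\ph,s)\,e^{v(\ph,s)} .
\end{equation}
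We denote by $z_\be(\ph,s)$ the component of $\log z(\ph,s)$ in $\fg'_\be$. The cocycle relation becomes
\begin{equation}\label{eqncocz}
z(\ph,st)=z(\ph,s)\;e^{v(\ph,s)}z(\ph s,t)\,e^{-v(\ph,s)} .
\end{equation}

\begin{Lem}\label{lemvanish}
Let $a\in\fa$ be such that $z(\cdot,e^a)=1$ almost everywhere. Let $s\in S$ be such that the sequence $s_k:=e^{-ka}se^{ka}$, $k\geq0$, is bounded. Then $z_\be(\cdot,s)=0$ almost everywhere, for each $\be\in\Si'^+$ with $\be(Ta)<0$.
\end{Lem}

\begin{proof}
By \eqref{eqncocz}, one has $z(\cdot,e^{ka})=1$ almost everywhere. Applying \eqref{eqncocz} to both sides of $se^{ka}=e^{ka}s_k$, we get
$$
z_\be(\ph,s)=e^{\be(v(\ph,e^{ka}))}\,z_\be(\ph e^{ka},s_k)
$$
almost everywhere. The first factor tends to $0$ by Lemma \ref{lembirkhoff}. The second is bounded in probability. Indeed, in \eqref{eqndefz}, the cocycles $\chi(\cdot,s_k)$ and $v(\cdot,s_k)$ are uniformly bounded, while $n(\ph e^{ka})$ and $n(\ph e^{ka}s_k)$ have the same law as $n(\ph)$. So the left-hand side vanishes almost everywhere.
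\end{proof}

This lemma applies to $a=\pm a_0$ and to every $s\in A$. Since $\be(Ta_0)$ is never zero, we obtain:
\begin{equation}\label{eqnza}
\mbox{for every $a\in\fa$, one has $z(\cdot,e^a)=1$ almost everywhere.}
\end{equation}

\subsection{Root groups}

\begin{quotation}
We show that the reduced cocycle sends root groups non-trivially into root groups, and we complete the proof of Proposition \ref{prolyap}.
\end{quotation}

For $\al\in\Si^+$, let $V_\al$ be the group $U'_\be$ if there is $\be\in\Si'^+$ such that $\be\circ T$ is a positive multiple of $\al$, and the trivial group otherwise.

\begin{Lem}\label{lemroot}
Let $\al\in\Si^+$.\\
$a)$ For every $u\in U_\al$, one has $z(\cdot,u)\in V_\al$ almost everywhere.\\
$b)$ There is $u\in U_\al$ such that $z(\cdot,u)\neq1$ almost everywhere.
\end{Lem}

\begin{proof}
$a)$ Let $\be\in\Si'^+$ be such that the non-zero form $\be\circ T$ is not a positive multiple of $\al$. There is $a\in\fa$ with $\al(a)\geq0$ and $\be(Ta)<0$. The sequence $e^{-ka}ue^{ka}$ is bounded for $k\geq0$. By \eqref{eqnza} and Lemma \ref{lemvanish}, $z_\be(\cdot,u)$ vanishes almost everywhere.

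$b)$ We show that the set $E:=\{(\ph,u)\mid z(\ph,u)=1\}$ is negligible for $\la\otimes\nu_\al$. Fix $a$ with $\al(a)<0$. By \eqref{eqncocz} and \eqref{eqnza}, for almost every $(\ph,u)$ in $E$ one has $z(\ph,ue^{ka})=1$, and therefore
$$
\ph(ue^{ka}o)=n(\ph)\,e^{v(\ph,ue^{ka})}\,n(\ph ue^{ka})^{-1}o'.
$$
The distance from this point to $y_k(\ph):=n(\ph)e^{kTa}o'$ is at most
$$
\|v(\ph,u)\|+\|v(\ph u,e^{ka})-kTa\|+d(o',n(\ph ue^{ka})\,o').
$$
Both $\ph u$ and $\ph ue^{ka}$ have law $\la$. By Lemma \ref{lembirkhoff}, this bound divided by $k$ tends to $0$ in probability.

On the other hand, $y_k(\ph)$ does not depend on $u$. By Lemma \ref{lemcount}, the probability that $d(\ph(ue^{ka}o),y_k(\ph))\leq\eps k$ tends to $0$. Hence $E$ is negligible.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prolyap}]
$b)$ By Lemma \ref{lemroot}, the group $V_\al$ is not trivial.

$c)$ Choose $u_1\in U_{\al_1}$ and $u_2\in U_{\al_2}$ as in Lemma \ref{lemroot}.$b$. Write $u_1u_2=u_2u_1u_3$. In the first case $u_3=1$, and in the second case $u_3\in U_{\al_1+\al_2}$. Apply \eqref{eqncocz} to both sides. Since $A'$ normalizes the groups $V_\al$, Lemma \ref{lemroot} gives, for almost every $\ph$, an identity
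$$
z_1z_2=z_2'\,z_1'\,z_3\qquad\mbox{with $z_i,z_i'\in V_{\al_i}$ and $z_i\neq1$ for $i=1,2$}.
$$
Here $z_3=1$ in the first case, and $z_3\in V_{\al_1+\al_2}$ in the second.

Write $V_{\al_i}=U'_{\be_i}$. Let $W$ be the group generated by the $U'_\be$ with $\be$ in the open cone spanned by $\be_1$ and $\be_2$. It contains $z_3$. It is normal in the group $V_{\al_1}V_{\al_2}W$, and the quotient is the direct product $V_{\al_1}\times V_{\al_2}$. Hence $z'_1=z_1$ and $z'_2=z_2$, so that $z_1^{-1}z_2^{-1}z_1z_2=z_3$. We conclude with Lemma \ref{lemcomm}.

$d)$ Assume that such a vector $\xi$ exists, and choose $n$ with values in $\exp(\fn'_\xi)$. Then $z(\cdot,s)$ takes values almost everywhere in $\exp(\fn'_\xi)$. By Lemma \ref{lemroot}, every group $V_\al=U'_\be$ meets $\exp(\fn'_\xi)$ non-trivially, so that $\be(\xi)=0$. Thus all the roots of $\Si$ vanish on the non-zero vector $T^{-1}\xi$. This is absurd.
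\end{proof}

\section{Root systems}\label{secroot}

In this chapter we deduce \eqref{eqnpos} from Proposition \ref{prolyap}.

\begin{Prop}\label{propos}
Assume that $X$ has no more irreducible factors than $Y$. Let $T:\fa\to\fa'$ be a linear isomorphism satisfying Assertions $b)$ and $c)$ of Proposition \ref{prolyap}. Then
\begin{equation}\label{eqnposa}
\langle Ta,TH\rangle>0\quad\mbox{for all non-zero $a\in\fa^+$}.
\end{equation}
In particular $T$ satisfies \eqref{eqnpos}.
\end{Prop}

The last assertion follows from the inclusion $T^{-1}(\fa'^+)\subset\fa^+$, which is a consequence of $b)$.

We identify $\fa'^*$ with $\fa^*$ by means of $T$. Every root of $\Si$ is then proportional to a root of $\Si'$, and $(\cdot,\cdot)_T$ is the scalar product of $\Si'$. Unless otherwise stated, lengths and angles refer to $(\cdot,\cdot)_T$.

\subsection{The Gram matrix}

\begin{quotation}
We reduce to irreducible root systems, and list the possible shapes of $T$.
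\end{quotation}

Two adjacent simple roots of $\Si$ span a plane containing at least three root lines of $\Si'$. They therefore lie in the span of a single irreducible component of $\Si'$. So each component of $\Si$ lies in the span of one component of $\Si'$, as was also observed in \cite{Ng}. Since $\Si$ spans $\fa^*$ and has no more components than $\Si'$, the components correspond bijectively and have the same spans. Hence $T$ respects the orthogonal decompositions of $\fa$ and $\fa'$ into irreducible factors, and it suffices to prove \eqref{eqnposa} on each factor.

We now assume that $\Si$ and $\Si'$ are irreducible of rank $r$. Let $\al_1,\dots,\al_r$ be the simple roots of $\Si$.

\begin{Lem}\label{lemgram}
One of the following holds.\\
$(1)$ The map $T$ is a similarity.\\
$(2)$ One has $r=2$, and the sector $T(\fa^+)$ has angle at most $\pi/2$.\\
$(3)$ The system $\Si$ has type $A_r$ with $r\geq2$. Up to a positive factor, the Gram matrix $((\al_i,\al_j)_T)$ is obtained from the Cartan matrix by adding a number $t\geq0$ to the entries $(1,r)$ and $(r,1)$.
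\end{Lem}

\begin{proof}
When $r=1$ we are in case $(1)$.

{\it Rank two.} Let $m$ and $m'$ be the numbers of walls of $\Si$ and $\Si'$. They belong to $\{3,4,6\}$. The walls of $\Si'$ are equally spaced, so the angle of $T(\fa^+)$ is a multiple of $\pi/m'$ and is at most $\pi-(m-1)\pi/m'$. If it exceeds $\pi/2$, then $m=3$, $m'=6$, and the images of the three walls make the angles $2\pi/3$, $\pi/6$, $\pi/6$. In this case $\al_1$ and $\al_2$ make an angle $\pi/3$, which is bisected by $\al_1+\al_2$. So they have the same length, and we are in case $(3)$ with $t=2$.

From now on $r\geq3$. Then $\Si'$ has no subsystem of type $G_2$. A plane containing at least three root lines of $\Si'$ contains either three lines spaced by $\pi/3$, or four lines spaced by $\pi/4$.

{\it Types $B_r$, $C_r$, $BC_r$ and $F_4$.} There is a basis $(\epsilon_i)$ of $\fa^*$, orthonormal for the metric of $X$, such that all the $\epsilon_i$ and $\epsilon_i\pm\epsilon_j$ are proportional to roots of $\Si$. For $i\neq j$, the four lines directed by $\epsilon_i$, $\epsilon_i+\epsilon_j$, $\epsilon_j$, $\epsilon_j-\epsilon_i$ come in this cyclic order, and they must be spaced by $\pi/4$. Hence $\epsilon_i$ and $\epsilon_j$ are orthogonal and have the same length. We are in case $(1)$.

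{\it Types $A_r$, $D_r$ and $E_r$.} Whenever $\al$, $\al'$ and $\al+\al'$ are roots of $\Si$, they are the sides of a triangle that is either equilateral or right isosceles. In both cases {\it the two shortest sides have the same length}.

Let $\al_i$ and $\al_j$ be adjacent simple roots. Their angle is $2\pi/3$, $\pi/2$ or $3\pi/4$, and the last value is excluded by $c)$. In the two remaining cases they have the same length. We may therefore rescale so that $(\al_i,\al_i)_T=2$ for all $i$.

Write the Gram matrix as the sum of the Cartan matrix and a matrix $(\omega_{ij})$. One has $\omega_{ii}=0$. One has $\omega_{ij}\in\{0,1\}$ for adjacent nodes and, by $c)$, $\omega_{ij}\geq0$ for non-adjacent nodes. A positive root $\al=\sum n_i\al_i$ satisfies
$$
(\al,\al)_T=2+\sum_{i,j}\omega_{ij}n_in_j .
$$
If $\al$ is not the highest root, then $\al+\al_k$ is a root for some $k$. The formula above shows that $\al_k$, $\al$, $\al+\al_k$ have non-decreasing lengths. Hence $(\al,\al)_T=2$, and $\omega_{ij}=0$ whenever $n_in_j\neq0$.

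For $i\neq j$, apply this to the sum of the simple roots on the path joining $i$ to $j$ in the Dynkin diagram. This sum is a root. It is the highest root only when $\Si$ has type $A_r$ and $\{i,j\}=\{1,r\}$. So we are in case $(1)$ or $(3)$.
\end{proof}

\subsection{Positivity}

\begin{quotation}
We check Inequality \eqref{eqnposa} in each of the three cases.
\end{quotation}

\begin{proof}[Proof of Proposition \ref{propos}]
In case $(1)$, the number $\langle Ta,TH\rangle$ is a positive multiple of $\langle a,H\rangle$, which is positive by the definition of $H$.

In case $(2)$, the vector $TH$ is interior to a sector of angle at most $\pi/2$. It makes an acute angle with every non-zero vector of this sector.

In case $(3)$, write the linear form $a\mapsto\langle Ta,TH\rangle$ as $\sum x_j\al_j$. We must show that all the $x_j$ are positive. Taking the scalar product with $\al_i$ gives
$$
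\sum_j(\al_i,\al_j)_T\,x_j=\al_i(H).
$$
In type $A_r$ all the roots have the same multiplicity, so the right-hand side is a positive number independent of $i$. The Gram matrix is invertible and invariant under $i\mapsto r+1-i$, hence $x_r=x_1$. Set $x_0=x_{r+1}:=-tx_1$. The equations above then imply
$$
2x_i-x_{i-1}-x_{i+1}>0\qquad\mbox{for $1\leq i\leq r$}.
$$
The sequence $x_0,\dots,x_{r+1}$ is thus strictly concave, with equal endpoints. So $x_1>x_0=-tx_1$, which gives $x_1>0$. By concavity, $x_i\geq x_1>0$ for $1\leq i\leq r$.
\end{proof}

\section{End of the proofs}\label{secend}

We now assemble the previous results. Until Section \ref{secexamples}, the spaces $X$ and $Y$ have the same rank.

\subsection{Uniqueness and necessity of stability}

\begin{quotation}
Both statements come from the fact that a tame map cannot take its values in a parallel set.
\end{quotation}

\begin{Lem}\label{lemparallel}
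The image of a tame map $f:X\to Y$ is not contained in the parallel set of a geodesic.
\end{Lem}

\begin{proof}
Otherwise, for some unit vector $\xi\in\fa'^+$, a recentering of $f$ takes its values in $Y_\xi$. The set of $\ph\in\Om_f$ with $\ph(X)\subset Y_\xi$ is then non-empty and compact. It is $S$-invariant, since $\chi(\ph,s)\in S'_\xi$ for such a map $\ph$. So it carries an ergodic invariant probability measure. This contradicts Proposition \ref{prolyap}.$d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmiff}]
If $f$ is stable, so is the tame map $\widetilde f$ of Fact \ref{factsmooth}. Proposition \ref{proexist} then provides a harmonic map at bounded distance from $f$.

{\it Necessity.} Let $h$ be harmonic with $d(h,f)<\infty$. Then $h$ is tame (Section \ref{secdirichlet}), and its hull $\Om_h$ consists of harmonic maps. Let $\la$ be an ergodic invariant probability measure on $\Om_h$, and let $\xi\in\fa'^+$ be a unit vector. Since $b_\xi$ is convex, the continuous function $\langle\xi,\Psi\rangle$ is non-negative on $\Om_h$. By Lemma \ref{lemdrift}, its integral is $\langle\xi,T_\la H\rangle$.

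Suppose that this integral is zero. Then $\langle\xi,\Psi\rangle$ vanishes on the support of $\la$, which is $S$-invariant. By \eqref{eqnpsi}, for $\ph$ in this support, the function $b_\xi\circ\ph$ is harmonic. By \eqref{eqncomp}, the differential $D\ph$ takes its values in the kernel of $D^2b_\xi$. Hence $\ph(X)$ lies in the leaf $Y_\xi$ through $o'$, contradicting Lemma \ref{lemparallel}.

Thus \eqref{eqnpos} holds for every such $\la$. By Proposition \ref{procrit} the map $h$ is stable, and so is $f$.

{\it Uniqueness.} We use a recentering argument, as in \cite{LW,BH2,RS}. Let $h_0$ and $h_1$ be harmonic maps at bounded distance from $f$, and assume that $\delta:=d(h_0,h_1)>0$. Choose $g_j\in G$ such that $d(h_0(g_jo),h_1(g_jo))$ tends to $\delta$, and $g'_j\in G'$ such that $g'_jh_0(g_jo)=o'$. After extraction, the maps $g_j'\circ h_i\circ g_j$ converge to tame harmonic maps $\ph_i$. The subharmonic function $x\mapsto d(\ph_0(x),\ph_1(x))$ reaches its maximum $\delta$ at $o$, so it is constant.

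Let $\eta_x:\R\to Y$ be the unit speed geodesic with $\eta_x(0)=\ph_0(x)$ and $\eta_x(\delta)=\ph_1(x)$. Differentiating $\eta_x$ with respect to $x$ in a direction $e\in T_xX$ gives a Jacobi field $J$ along $\eta_x$. Since the distance is constant, the tangential part of $J$ is parallel.

Apply \eqref{eqncomp} to the harmonic map $(\ph_0,\ph_1)$ and to the distance function on $Y\times Y$. It shows that the Hessian of this convex function vanishes on $(D\ph_0\,e,D\ph_1\,e)$. By the second variation formula, this Hessian is at least $\int_0^\delta\|J_\perp'\|^2$, where $J_\perp$ is the normal part of $J$. So $J$ is parallel on $[0,\delta]$, and by analyticity on the whole of $\R$.

The norm of $J$ is therefore constant, equal to $\|D\ph_0\,e\|$. It follows that each geodesic $\eta_x$ stays at bounded distance from $\eta_o$. So $\ph_0(X)$ lies in the parallel set of $\eta_o$. This contradicts Lemma \ref{lemparallel}.
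\end{proof}

The proof gives a third condition equivalent to those of Theorem \ref{thmiff}: Inequality \eqref{eqnpos} holds for every ergodic invariant probability measure on $\Om_{\widetilde f}$. To see that it is necessary, note that each such measure is the image of an invariant measure on the joint hull of the pair $(\widetilde f,h)$, on which the two cocycles $v$ differ by a bounded amount. We will not need this.

\subsection{Existence}

\begin{quotation}
We combine Chapters \ref{secharm} to \ref{secroot}.
\end{quotation}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Fix $c$. Let $\Om$ be the hull generated by all the maps $\widetilde f$ that Fact \ref{factsmooth} attaches to $c$-regular maps $f$. By Propositions \ref{prolyap} and \ref{propos}, the Lyapunov map of every ergodic invariant probability measure on $\Om$ satisfies \eqref{eqnpos}. By Proposition \ref{procrit}, there is $\ell=\ell(X,Y,c)$ such that $m_{\widetilde f}(\ell)\geq1$ for all these maps. Proposition \ref{proexist} gives a harmonic map $h$ for which $d(h,\widetilde f)$, and hence $d(h,f)$, is bounded in terms of $X$, $Y$ and $c$. Uniqueness follows from Theorem \ref{thmiff} applied to $\widetilde f$.
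\end{proof}

\subsection{Counterexamples}\label{secexamples}

\begin{quotation}
We show that neither assumption of Theorem \ref{thmmain} can be removed.
\end{quotation}

\begin{proof}[Proof of Proposition \ref{procounter}]
We use upper half-space models.

$a)$ The map $f(x+iy):=(x+iy,\,i/y)$ is quasiisometric, since its second component is Lipschitz. The Busemann function $b(w_1,w_2):=-\log{\rm Im}\,w_2$ satisfies $\Delta(b\circ f)=\Delta\log y=-1$. If $h$ were harmonic with $d(h,f)<\infty$, the bounded function $b\circ h-b\circ f$ would have Laplacian at least $1$. This is impossible by Lemma \ref{lemmean}.

$b)$ We use one of the $AN$-maps of Fisher and Whyte \cite{FW}. Write the points of $X=\HH^2\times\HH^3$ as $p=(x_1,y_1,x_2,y_2)$, with $x_1\in\R$, $x_2\in\C$ and $y_1,y_2>0$. Set
$$
g(p):=(y_1y_2)^{-1/3}\begin{pmatrix}y_1&0&x_1\\0&y_2&x_2\\0&0&1\end{pmatrix}
\qquad\mbox{and}\qquad f(p):=g(p)\,o'.
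$$
The map $g$ is a homomorphism from $S$ to $S'$.

Let $d_i$ be the distance from $(x_i,y_i)$ to $(0,1)$ in the $i$-th factor. Up to bounded factors, $e^{d_i}$ equals
$$
\max(1,y_i,|x_i|)\cdot\max(1,1/y_i,|x_i|/y_i).
$$
Hence, up to bounded factors, $\|g(p)\|\,\|g(p)^{-1}\|$ lies between $e^{\max(d_1,d_2)}$ and $e^{d_1+d_2}$. Since $d(o',go')$ is comparable to $\log(\|g\|\,\|g^{-1}\|)$ and $f$ is equivariant, $f$ is quasiisometric.

Let $\xi\in\fa'^+$ be the unit vector proportional to ${\rm diag}(2,-1,-1)$. The function $b_\xi\circ f$ is a positive multiple of $\log y_2-2\log y_1$. One has $\Delta\log y_1=-1$ on $\HH^2$ and $\Delta\log y_2=-2$ on $\HH^3$. So $b_\xi\circ f$ is harmonic, and $m_f(R)\leq0$ for all $R$. Both spaces have rank $2$ and $f$ is not stable. By Theorem \ref{thmiff}, no harmonic map lies at bounded distance from $f$.
\end{proof}

Taking $x_2$ real gives a similar example from a product of two hyperbolic planes, of curvatures $-1$ and $-\kappa$ with $\kappa\geq2$, to ${\rm SL}_3(\R)/{\rm SO}(3)$. In that case $\Delta(b_\xi\circ f)$ is a positive multiple of $2-\kappa$, so that $b_\xi\circ f$ is superharmonic.

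{\small
\begin{thebibliography}{99}

\bibitem{BST} I.~Benjamini, O.~Schramm and \'A.~Tim\'ar. On the separation profile of infinite graphs. {\it Groups Geom. Dyn.} 6 (2012).

\bibitem{BH1} Y.~Benoist and D.~Hulin. Harmonic quasi-isometric maps between rank one symmetric spaces. {\it Ann. of Math.} 185 (2017). arXiv:1508.06425.

\bibitem{BH2} Y.~Benoist and D.~Hulin. Harmonic quasi-isometric maps II: negatively curved manifolds. {\it J. Eur. Math. Soc.} 23 (2021).

\bibitem{Be} O.~Bensaid. Coarse embeddings of symmetric spaces and Euclidean buildings. arXiv:2201.06442.

\bibitem{BT} A.~Borel and J.~Tits. Groupes r\'eductifs. {\it Publ. Math. IH\'ES} 27 (1965).

\bibitem{Bo} N.~Bourbaki. {\it Groupes et alg\`ebres de Lie, Chapitres 4, 5 et 6}. Hermann, 1968.

\bibitem{BRW} A.~Brown, F.~Rodriguez Hertz and Z.~Wang. Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds. {\it Ann. of Math.} 196 (2022).

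\bibitem{Ch} S.-Y.~Cheng. Liouville theorem for harmonic maps. {\it Proc. Sympos. Pure Math.} 36 (1980).

\bibitem{Eb} P.~Eberlein. {\it Geometry of nonpositively curved manifolds}. University of Chicago Press, 1996.

\bibitem{EF} A.~Eskin and B.~Farb. Quasi-flats and rigidity in higher rank symmetric spaces. {\it J. Amer. Math. Soc.} 10 (1997).

\bibitem{FW} D.~Fisher and K.~Whyte. Quasi-isometric embeddings of symmetric spaces. {\it Geom. Topol.} 22 (2018).

\bibitem{FLS} T.~Foertsch, A.~Lytchak and V.~Schroeder. Nonpositive curvature and the Ptolemy inequality. {\it Int. Math. Res. Not.} (2007).

\bibitem{GT} D.~Gilbarg and N.~Trudinger. {\it Elliptic partial differential equations of second order}. Springer, 2001.

\bibitem{Ha} R.~Hamilton. {\it Harmonic maps of manifolds with boundary}. Lecture Notes in Math. 471, Springer, 1975.

\bibitem{HMT} D.~Hume, J.~Mackay and R.~Tessera. Asymptotic dimension for covers with controlled growth. arXiv:2303.01969.

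\bibitem{KL} B.~Kleiner and B.~Leeb. Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings. {\it Publ. Math. IH\'ES} 86 (1997).

\bibitem{LM} M.~Lemm and V.~Markovic. Heat flows on hyperbolic spaces. {\it J. Differential Geom.} 108 (2018).

\bibitem{LW} P.~Li and J.~Wang. Harmonic rough isometries into Hadamard space. {\it Asian J. Math.} 2 (1998).

\bibitem{Ma1} V.~Markovic. Harmonic maps between 3-dimensional hyperbolic spaces. {\it Invent. Math.} 199 (2015).

\bibitem{Ma2} V.~Markovic. Harmonic maps and the Schoen conjecture. {\it J. Amer. Math. Soc.} 30 (2017).

\bibitem{Ng} T.~Nguyen. Quasi-isometric embeddings of symmetric spaces and lattices: reducible case. arXiv:1810.09637.

\bibitem{RS} J.~M.~Riestenberg and P.~Smillie. Harmonic maps to Hadamard spaces and a universal higher Teichm\"uller space. arXiv:2511.11469.

\bibitem{Sh} Y.~Shalom. Harmonic analysis, cohomology, and the large-scale geometry of amenable groups. {\it Acta Math.} 192 (2004).

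\bibitem{SW} H.~Sidler and S.~Wenger. Harmonic quasi-isometric maps into Gromov hyperbolic CAT(0)-spaces. arXiv:1804.06286.

\bibitem{To} O.~To\v si\'c. Harmonic projections in negative curvature II: large convex sets. arXiv:2310.05796.

\bibitem{Zi} R.~Zimmer. {\it Ergodic theory and semisimple groups}. Birkh\"auser, 1984.

\end{thebibliography}
}

\end{document}
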